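# Parabolic ends and Huber's theorem in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we prove Huber's finiteness theorem for the $Q$-curvature on general complete 4-manifolds. Suppose that the negative part of the $Q$-curvature is integrable and that, outside a compact set, the scalar curvature is nonnegative and the Yamabe constant is positive. We show that the manifold is conformal to a compact orbifold, carrying a continuous metric, with finitely many points removed. The manifold is not assumed to be a domain in a larger one, and nothing is assumed about its topology or its Weyl tensor. Finite topological type and square integrability of the Weyl tensor are conclusions. None of the three hypotheses can be dropped.

*Mathematics Subject Classification:* 53C18, 53C21, 53C23, 31C12.

*Keywords:* Huber's theorem, $Q$-curvature equations, conformal compactification, parabolic ends, Ricci-flat orbifolds.

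## 1. Introduction

In this paper we use the $Q$-curvature equation to determine the topology and the conformal type of the ends of complete 4-manifolds. The model is Huber's theorem [Hu]: a complete surface whose Gauss curvature has integrable negative part is conformal to a closed surface with finitely many points removed. The higher dimensional analogues in [CQY, CH, CL, MQ] start from a domain in a given manifold and show that its complement is finite. Huber's theorem also *produces* the closed surface. Laurain and Martino [LM] have pointed out that those analogues lack this part. It is the part we prove here in dimension 4.

We call a noncompact 4-manifold $(M,h)$ *parabolic* if there are compactly supported Lipschitz functions $0\le\gamma_j\le1$, eventually equal to 1 on each compact set, with $\int|\nabla\gamma_j|^4dv\to0$. This property is conformally invariant. We say that $(M,h)$ has a *finite point compactification* if the following two conditions hold.

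- $M$ is diffeomorphic to $\bar M\setminus\{p_1,\dots,p_N\}$, where $\bar M$ is a closed smooth orbifold whose singular points are among the $p_j$.
- $h$ extends to a continuous Riemannian metric on $\bar M$.

In that case $M$ is the interior of a compact manifold whose boundary components are spherical space forms. Our analytic result is a removable singularity theorem in which the singular set is not given in advance.

**Theorem 1.1.** *Let $(M^4,h)$ be a connected, noncompact, parabolic Riemannian manifold with finite volume and finitely many ends. Suppose that $\mathrm{Ric}\in L^2$ and that, for some compact set $K$,*
$$\|\varphi\|_{L^4}^2\le C_S\|\nabla\varphi\|_{L^2}^2\qquad\text{for all }\varphi\in C_c^\infty(M\setminus K).\tag{1.1}$$
*Then $(M,h)$ has a finite point compactification and $\mathrm{Rm}\in L^2$.*

The proof studies the distance $\rho$ to infinity. On blow-up limits, which are Ricci-flat orbifolds, $\log\rho$ is 4-superharmonic, and it is 4-harmonic only on flat cones. Parabolicity forces one limit to contain a long conical neck. A quantization of volume then forces all limits to be cones.

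In dimension 4 the $Q$-curvature and the Paneitz operator are
$$Q=\tfrac16\big(-\Delta R+R^2-3|\mathrm{Ric}|^2\big),\qquad Pu=\Delta^2u+\operatorname{div}\big(2\mathrm{Ric}(\nabla u)-\tfrac23R\nabla u\big).$$
For $g=e^{2u}h$ they are related by the $Q$-curvature equation
$$P_hu+Q_h=Q_ge^{4u}.\tag{1.2}$$
The Yamabe constant of an open set $E\subset M$ is the conformal invariant
$$Y(E)=\inf_{0\ne\varphi\in C_c^\infty(E)}\ \|\varphi\|_{L^4}^{-2}\int\big(|\nabla\varphi|^2+\tfrac16R\varphi^2\big)dv .$$
The main result of the paper is the following.

**Theorem 1.2.** *Let $(M^4,g)$ be a complete, connected, noncompact Riemannian manifold. Suppose that, for some compact set $K$,*
$$R_g\ge0\ \text{ on }M\setminus K,\qquad \int_MQ_g^-\,dv_g<\infty,\qquad Y(M\setminus K)>0 .\tag{1.3}$$
*Then $g$ is conformal to a smooth metric $h$ that has a finite point compactification and $\mathrm{Rm}_h\in L^2$. In particular $M$ has finite topological type, and*
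$$\int_M\big(|Q_g|+|W_g|^2\big)dv_g<\infty .$$
*Conversely, if such a metric $h$ exists, then $Y(M\setminus K)>0$ for some compact set $K$.*

Chang, Qing and Yang [CQY] treated domains in $S^4$ under pointwise curvature bounds. Ma and Qing [MQ, Theorem 1.5] removed those bounds and allowed domains in any 4-manifold, assuming the first two conditions in (1.3). In their setting the third condition is automatic, and Theorem 1.2 recovers their result (Remark 4.2). In [LM] a background metric is constructed on an end that is already known to be a punctured cone, assuming among other things that $\mathrm{Rm}\in L^2$ and that the Bach tensor is in $L^p$ for some $p>1$. Results on compactness, ends and fundamental groups under sign conditions on $Q$ are in [JLW, Li].

For Ricci-flat manifolds with Euclidean volume growth, finite topological type is a theorem of Cheeger and Naber [CN]. We use their theory, in the form given by Bamler [Ba]. If $Q^-\in L^1$ is replaced by $\mathrm{Ric}>0$, finiteness fails by Menguy's examples [Me]. So it is the $Q$-curvature that takes over the role of the Gauss curvature here.

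The paper is organized as follows. In Section 2 we study limits of metrics whose Ricci curvature tends to zero in $L^2$. In Section 3 we prove Theorem 1.1. In Section 4 we derive integral estimates from (1.2), prove Theorem 1.2, and give examples.

## 2. On metrics with small Ricci curvature in $L^2$

All manifolds have dimension 4. We write $g_0$ for the Euclidean metric and $B_r$ for the Euclidean ball about the origin. We work in regions where the Sobolev inequality (1.1) holds. In such a region every relatively compact ball satisfies $\operatorname{Vol}B(y,s)\ge vs^4$, with $v=v(C_S)>0$ [He, Lemma 2.2]. Constants in this section depend only on $C_S$. The Euler form $\mathcal E$ satisfies
$$32\pi^2\,\mathcal E=\big(|\mathrm{Rm}|^2-4|\mathrm{Ric}|^2+R^2\big)dv .\tag{2.1}$$

### 2.1. Bi-Lipschitz coordinates

Coulomb frames are a familiar source of coordinates; see [MR] for curvature in a Lorentz space slightly smaller than $L^2$. For $L^2$ itself we combine them with a theorem of Bourgain and Brezis.

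**Lemma 2.1.** *Let $\xi$ be a continuous 1-form on $B_1$ with $\|d\xi\|_{L^4}\le\varepsilon$, where $\varepsilon>0$. Then $|\xi-dF|\le C\varepsilon$ on $B_{1/2}$ for some smooth function $F$.*

*Proof.* The Poincaré lemma with $L^4$ estimates and a cutoff give a compactly supported 1-form $X$ with $dX=d\xi$ on $B_{3/4}$ and $\|\nabla X\|_{L^4}\le C\varepsilon$. By [BB, Theorem 5] there is a 1-form $X'$ with $dX'=dX$ and $\|X'\|_{L^\infty}\le C\|\nabla X\|_{L^4}$. So $\xi-X'$ is the differential of a Lipschitz function on $B_{3/4}$. Mollify this function at a scale on which $\xi$ oscillates by less than $\varepsilon$. ∎

Almost isometries that are uniformly close need not be $C^1$ close. We patch them as follows.

**Lemma 2.2.** *Let $(X,h)$ be a Riemannian manifold, $V\subset X$ open and $A\subset V$ compact. Let $\tau_i:V\to X$ be smooth, with $\tau_i\to\mathrm{id}$ and $\tau_i^*h\to h$ locally uniformly. For large $i$ there are diffeomorphisms $\tau_i'$ of $X$ with the same two properties, equal to $\tau_i$ near $A$ and to the identity outside a fixed compact subset of $V$.*

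*Proof.* Take a smooth function $t:V\to[0,1]$ that vanishes near $A$ and equals 1 outside a compact subset of $V$. For small $\lambda$, let $\sigma_i(x)$ be the average of $\tau_i$ against a radial mollifier of radius $\lambda t(x)$, formed in normal coordinates at $x$.

By John's theorem [Jo], if the differential of a map of a ball is uniformly close to $O(4)$, then it is close in the mean to a single orthogonal matrix. Hence $d\sigma_i$ is within $o(1)+O(\lambda)$ of an isometry. Where $t=1$ we have $\sigma_i\to\mathrm{id}$ locally in $C^1$, and there we interpolate to the identity with a cutoff. The result is a proper local diffeomorphism homotopic to the identity, hence a diffeomorphism. Finally let $\lambda\to0$ slowly. ∎

Suppose that $(M_i,h_i)$ converges to $X$ in the pointed Gromov–Hausdorff sense. We say that the convergence is $C^0$ on a smooth open set $V\subset X$ if there are smooth embeddings $\Phi_i:V\to M_i$ that converge to the identity and satisfy $\Phi_i^*h_i\to h$ uniformly.

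If this holds near each point of an open set, it holds on every relatively compact open subset. Indeed, let $\Phi_i$ and $\Phi_i'$ be given near compact sets $A$ and $A'$. Lemma 2.2, applied to $\tau_i=\Phi_i'^{-1}\Phi_i$, makes $\Phi_i$ and $\Phi_i'\tau_i'$ agree near $A\cap A'$. The patched map is injective on balls of a fixed size, as one sees by lifting radial segments. Since it converges to the identity, it is injective for large $i$.

A *$\delta$-chart* of radius $r$ at $x$ is a smooth embedding $\phi:B_r\to M$ with $\phi(0)=x$ and $e^{-\delta}g_0\le\phi^*h\le e^\delta g_0$.

**Proposition 2.1.** *There are $\varepsilon_0,c,C>0$ with the following property. If $B(x,r)$ is relatively compact, satisfies (1.1), and $\|\mathrm{Rm}\|_{L^2(B(x,r))}\le\varepsilon$ with $0<\varepsilon\le\varepsilon_0$, then $x$ has a $C\varepsilon$-chart of radius $cr$.*

*Proof.* **Step I.** We show that a 1-chart of radius $s$ with image in $B(x,r)$ yields a $C\varepsilon$-chart of radius $s/10$ at the same point. Take $s=1$. Uhlenbeck's theorem [Uh, Theorem 1.3] gives an orthonormal coframe $\theta$ on $B_{3/4}$ whose connection form satisfies
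$$d^*\omega=0,\qquad\|\omega\|_{W^{1,2}}\le C\varepsilon,$$
where $d^*$ is Euclidean. Since $d\theta=-\omega\wedge\theta$, we have $\|d\theta\|_{L^4}\le C\varepsilon$. Lemma 2.1 gives a smooth map $F:B_{3/8}\to\mathbb R^4$ with $|\theta-dF|\le C\varepsilon$. In particular $|dF(\zeta)|\ge|\zeta|/2$ for all vectors $\zeta$. Lifting radial segments, we get an inverse branch of $F$ on the ball of radius $1/10$ about $F(0)$. This is the required chart.

**Step II.** Let $s(y)$ be the supremum of the radii of 1-charts at $y$. By Step I it suffices to bound $s(x)/r$ from below. If this is impossible, there are examples with $r=1$, $\varepsilon_i\to0$ and $s(x_i)\to0$. Choose $y_i\in B(x_i,\frac12)$ at which $s(y)/(\frac12-\operatorname{dist}(x_i,y))$ is at most twice its infimum, and rescale so that $s(y_i)=1$.

Then $s\ge\frac14$ on balls about $y_i$ whose radii tend to infinity. By Step I their points have $o(1)$-charts of radius $1/50$. So a subsequence converges in $C^0$ to a complete flat manifold. It has Euclidean volume growth and is therefore $\mathbb R^4$. This gives $s(y_i)\ge2$ for large $i$, a contradiction. ∎

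### 2.2. Ricci-flat limits

**Proposition 2.2.** *After decreasing $\varepsilon_0$ the following holds. Let $B(x_i,1)\subset(M_i,h_i)$ be relatively compact balls satisfying (1.1), with $\|\mathrm{Rm}\|_{L^2}\le\varepsilon_0$ and $\|\mathrm{Ric}\|_{L^2}\to0$. Along a subsequence, concentric balls of a fixed radius converge in $C^0$ to a smooth Ricci-flat manifold, and the measures $|\mathrm{Rm}|^2dv$ converge weakly to that of the limit.*

*Proof.* We drop the index $i$, and shrink and rescale balls as needed.

We use the following linear fact. Let $\mathcal D$ be a first order operator with constant coefficients and injective symbol. Convolution with a left fundamental solution is bounded from $L^p(B_1)$ to $W^{1,p}(B_1)$ for $1<p<\infty$. Suppose that $V$ has compact support in $B_1$ and
$$\mathcal DV=a\nabla V+bV+e_1+e_2,$$
with $\|a\|_{L^\infty}+\|b\|_{L^4}$ small. A Neumann series gives
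$$V=V_1+V_2,\qquad\|V_j\|_{W^{1,p_j}}\le C\|e_j\|_{L^{p_j}},\tag{2.2}$$
for $p_1,p_2\in\{2,3\}$. If $b=0$, the exponent 6 is allowed as well.

**Step I.** In the chart of Proposition 2.1, take an oriented Coulomb frame $\theta$ as in its proof. Split $\omega=\omega^++\omega^-$ according to $\mathfrak{so}(4)=\mathfrak{so}(3)\oplus\mathfrak{so}(3)$. The anti-self-dual part of the curvature of $\omega^+$ and the self-dual part of the curvature of $\omega^-$ are components of the Ricci tensor. The Hodge star of $h$ is within $C\varepsilon_0$ of the Euclidean one. Together with $d^*\omega=0$, this gives an elliptic system
$$\mathcal D\omega=a\nabla\omega+b\,\omega+O(|\mathrm{Ric}|),\qquad|a|\le C\varepsilon_0,\quad|b|\le C|\omega| .$$
Apply (2.2) to a cutoff of $\omega$, with the cutoff error in $L^3$ and the Ricci term in $L^2$. By the Sobolev embedding,
$$\omega=\omega'+\omega'',\qquad\|\omega'\|_{L^{12}}\le C\varepsilon_0,\qquad\|\omega''\|_{L^4}\to0 .\tag{2.3}$$

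**Step II.** By Lemma 2.1 we may pass to coordinates $z$ in which $\theta=dz+O(\varepsilon_0)$. This does not affect (2.3). Let $x$ be the $h$-harmonic map to $\mathbb R^4$ with boundary values $z$, and write $dx=H\theta$ with a matrix function $H$. Then $\|H-I\|_{L^2}\le C\varepsilon_0$.

Written in the frame $\theta$, the equations $d(H\theta)=0$ and $d_h^*(H\theta)=0$ form a div-curl system $\mathcal DH=a\nabla H+bH$. Here $|a|\le C\varepsilon_0$, and $b$ is linear in $\omega$ with bounded coefficients. Two applications of (2.2) to cutoffs of $H-I$, with exponents 2 and 3, give $\|H-I\|_{W^{1,3}}\le C\varepsilon_0$. So $H$ is bounded in $L^{12}$. By (2.3), $bH$ is the sum of a term of size $C\varepsilon_0$ in $L^6$ and a term tending to zero in $L^3$. A third application gives
$$H=H'+H'',\qquad\|H'-I\|_{W^{1,6}}\le C\varepsilon_0,\qquad\|H''\|_{W^{1,3}}\to0 .$$

Put $\xi=H'\theta$. On one hand, $d\xi=-d(H''\theta)\to0$ in $L^3$. On the other hand,
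$$d\xi=\big(dH'\wedge\theta-H'\omega'\wedge\theta\big)-H'\omega''\wedge\theta,$$
where the bracket is bounded in $L^6$ and the last term tends to zero in $L^4$. By interpolation $d\xi\to0$ in $L^4$. Lemma 2.1 gives uniformly bi-Lipschitz coordinates $y$ with $\theta=(H')^{-1}dy+o(1)$ uniformly. Along a subsequence, $\theta$ therefore converges uniformly in these coordinates to a coframe $\theta_\infty\in W^{1,6}$.

**Step III.** In the coordinates $y$, the forms $\omega$ are bounded in $L^4$ and $d\omega$ is bounded in $L^2$. The weak limit of $\omega$ is the Levi-Civita connection of $\theta_\infty$. By the weak continuity of wedge products [RRT], the products $\omega\wedge\omega$, $\omega\wedge\omega\wedge\omega$ and $d\omega\wedge d\omega$ of components pass to the limit as distributions. Hence so do the curvature and the Euler form, which is the differential of a Chern–Simons form.

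The limit metric is thus a $W^{1,6}$ weak solution of $\mathrm{Ric}=0$. Its harmonic coordinates are of class $W^{2,6}\subset C^1$, and in them it is smooth by elliptic regularity. Approximating this coordinate change in $C^1$ by smooth ones gives $C^0$ convergence. The convergence of $|\mathrm{Rm}|^2dv$ follows from (2.1). ∎

### 2.3. Conical annuli

**Definition 2.1.** Let $\rho$ be a continuous function on $M$. We call $(M,h)$ *$\delta$-conical of order $k$ at scale $s$*, relative to $\rho$, if there are a group $\Gamma\subset SO(4)$ of order $k$ acting freely on $S^3$ and an embedding $\Psi$ of $\{\frac14\le|z|\le4\}/\Gamma$ into $M$ such that:

- $e^{-\delta}g_0\le s^{-2}\Psi^*h\le e^\delta g_0$ and $\big|s^{-1}\rho\circ\Psi-|z|\big|\le\delta$;
- the image of $\Psi$ contains $\{s/2\le\rho\le3s\}$, and $\|\mathrm{Rm}\|_{L^2}\le\delta$ on it.

When $\rho=\operatorname{dist}(y,\cdot)$, we say that the pair $(y,s)$ is $\delta$-conical.

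For small $\delta$, the lower volume bound gives $k\le k_0$ for some $k_0=k_0(v)$.

**Lemma 2.3.** *There is $\delta_0>0$ such that, if $(M,h)$ is $\delta_0$-conical of order at most $k_0$ at all scales in $[a,b]$, then*
$$\int_{\{2a\le\rho\le b/4\}}|\mathrm{Rm}|^2\le C\Big(1+\int_{\{a/2\le\rho\le3b\}}|\mathrm{Ric}|^2\Big).$$

*Proof.* At the scale $2^ja$, choose a slice $\Sigma_j=\Psi(\{|z|=t\}/\Gamma)$ with $t\in[1,\frac98]$ on which the rescaled curvature has $L^2$ norm at most $C\delta_0$. Lift the connection to $S^3$. Flat connections on $S^3$ are trivial. By Uhlenbeck's compactness theorem [Uh] in dimension 3, there is a gauge in which the $W^{1,2}$ norm of the lifted connection is $o(1)$ as $\delta_0\to0$. So the Chern–Simons invariant $c_j\in\mathbb R/\mathbb Z$ of $\Sigma_j$ for the Euler form satisfies $k_0!\,c_j=o(1)$.

The region between $\Sigma_0$ and $\Sigma_j$ is orientable, being a chain of orientable pieces glued along connected hypersurfaces. Let $I_j$ be the integral of $\mathcal E$ over it. Then $I_j\equiv c_j-c_0$ modulo $\mathbb Z$, so $k_0!\,I_j$ is close to an integer. Since $I_0=0$ and $|I_{j+1}-I_j|\le C\delta_0^2$, this integer is always zero. Now apply (2.1). ∎

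We write $\Theta(y,s)=\operatorname{Vol}B(y,s)/\operatorname{Vol}B_s$. On a complete Ricci-flat orbifold this is nonincreasing in $s$, with a limit $\Theta(\infty)$ independent of $y$. The next lemma is the annulus theorem of [CN], for orbifolds.

**Lemma 2.4.** *For every $\delta>0$ there is $\delta'\in(0,\delta)$ with the following property. Let $Z$ be a complete Ricci-flat orbifold with isolated singular points, with $\operatorname{Vol}B(y,s)\ge vs^4$ for all $y$ and $s$. If $\Theta(y,\delta's)-\Theta(\infty)\le\delta'$, then $(y,s)$ is $\delta$-conical of some order $k$ with $|\Theta(y,s)-1/k|\le\delta$. In particular, $\Theta(\infty)$ is the reciprocal of an integer.*

*Proof.* The results of [Ba] apply to Ricci-flat singular spaces that have mild singularities of codimension greater than 3 and are regular and tame in the sense of [Ba, §1.4]. The orbifold $Z$ is such a space, at all scales, with regularity and tameness constants depending only on $v$:

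- The singular set is discrete and minimizing geodesics do not pass through it. So the singularities are mild and of codimension 4.
- Singular points have density at most $\frac12$. By volume comparison, a ball of almost Euclidean volume contains a smooth concentric ball of definite size, on which [An] bounds the curvature. This is regularity.
- Tameness consists of two-sided volume bounds, energy estimates for the harmonic replacements of $\operatorname{dist}$ and $\operatorname{dist}^{-2}$, cutoff functions with bounded Laplacian, and a Gaussian upper bound for the heat kernel. The first two follow, as on manifolds, from volume and Laplacian comparison, the maximum principle and the Poincaré inequality. The last two hold by [MN] and [JLZ], since $Z$ is an $RCD(0,4)$ space [GKMS].

Let $r_{\mathrm{Rm}}(y)$ be the largest $r$ such that $B(y,r)$ is smooth and satisfies $|\mathrm{Rm}|<r^{-2}$ and $|\nabla\mathrm{Rm}|<r^{-3}$. Corollary 1.4 and Theorems 1.5 and 1.6 of [Ba] give the following. For (c) we pass to the orientation cover if necessary.

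(a) If $B(y,r)$ is sufficiently Gromov–Hausdorff close to a Euclidean ball, then $r_{\mathrm{Rm}}(y)\ge cr$.

(b) If $\eta$ is small and $\Theta(y,\eta r)-\Theta(y,32r)<\eta$, then $B(y,r)$ is $o(1)r$-close, as $\eta\to0$, to a ball about the vertex of a metric cone.

(c) $\operatorname{Vol}\big(\{r_{\mathrm{Rm}}<tr\}\cap B(y,r)\big)\le Ct^{7/2}r^4$ for $0<t<1$.

Take counterexamples with $s=1$ and $\delta'\to0$. By (b), a subsequence converges to a metric cone. By (a), the set where $r_{\mathrm{Rm}}$ tends to zero is exactly the set where the cone is not smooth, so it is invariant under dilations. If it contained a point other than the vertex, it would contain a segment. Then $\{r_{\mathrm{Rm}}<t\}$ would have volume at least $ct^3$ in a fixed ball, contradicting (c).

So the convergence is smooth away from the vertex, and the link is an Einstein 3-manifold, hence of curvature 1. The link is connected by the Poincaré inequality. The cone is therefore $\mathbb R^4/\Gamma$ and volumes converge, a contradiction. ∎

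### 2.4. Orbifold limits

**Proposition 2.3.** *Let $B(x_i,L_i)\subset(M_i,h_i)$ be relatively compact balls satisfying (1.1), with $L_i\to L\in(0,\infty]$ and $\|\mathrm{Ric}\|_{L^2}\to0$. Along a subsequence, the smaller concentric balls converge in the Gromov–Hausdorff sense, with convergence of volume, to a Ricci-flat orbifold with isolated singular points. Near each smooth point of the limit the convergence is as in Proposition 2.2.*

*Proof.* Fix $\delta\le\min\{\varepsilon_0,\delta_0\}$ much smaller than $k_0^{-2}$, and let $\delta'$ correspond to $\delta/2$ in Lemma 2.4. We argue by induction on $k$ under the additional hypothesis
$$\Theta(y,s)>\tfrac1{k+1}+\delta'\qquad\text{whenever }\operatorname{dist}(x_i,y)+s<L_i .\tag{2.4}$$
For $k=k_0$ this is automatic, provided $k_0$ was chosen large enough. By Lemma 2.4, a complete orbifold limit of a sequence satisfying (2.4) has $\Theta(\infty)\ge1/k$.

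**Step I.** Let $k=1$, and let $r(y)$ be the largest radius with $\|\mathrm{Rm}\|_{L^2(B(y,r))}\le\varepsilon_0$. Suppose that $r$ is not bounded below on some smaller ball. Select points as in Proposition 2.1 and rescale, so that $r(y_i)=1$ and $r\ge\frac14$ on balls whose radii tend to infinity. By Proposition 2.2 the limit is a complete Ricci-flat manifold. It is not flat, because the curvature measures converge. But $\Theta(\infty)\ge1$ forces it to be $\mathbb R^4$. Hence $r$ is bounded below, and Proposition 2.2 gives the conclusion.

**Step II.** Let $k\ge2$ and put
$$\sigma(y)=\inf\{s:\Theta(y,s)\le\tfrac1k+\delta'\}.$$
Call $(y,s)$ *bad* if $s\ge\sigma(y)/\delta'$ and $(y,s)$ is not $\delta$-conical of order $k$. In this step we prove the conclusion assuming that, on each smaller ball, there is $c>0$ such that no bad pair has $s\le c$ for large $i$.

Let $\eta$ be small and $r=\eta/\delta'$. For each point $z$ one of two alternatives holds. Either $\sigma>\eta$ on $B(z,3r)$, and the induction hypothesis applies there to balls of radius $\eta$. Or $z$ is within $3r$ of a point $z'$ such that $(z',s)$ is $\delta$-conical for $r\le s\le c$. In both cases $B(z,2r)$ is covered by a number of balls of radius $r$ that is bounded independently of $i$ and $z$. So a subsequence has a Gromov–Hausdorff limit. We may also assume that the sets $\{\sigma\le1/j\}$ converge for every $j$.

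Near a point $p$ of the limit, either $\sigma$ is bounded below and the induction hypothesis applies, or $p$ is a limit of points $z_i$ with $\sigma(z_i)\to0$. In the second case $(z_i,s)$ is $\delta$-conical of order $k$ for $o(1)\le s\le c$. By Proposition 2.2 a punctured ball about $p$ is smooth and Ricci-flat. By Lemma 2.3 its curvature is in $L^2$, and its annuli are connected.

Applying (1.1) to a function equal to 1 on $B(z_i,s)$ and to 0 outside $B(z_i,2s)$ gives $\operatorname{Vol}B(z_i,s)\le Cs^4$. So no volume is lost at $p$. An isolated singularity of an Einstein metric with connected annuli, $L^2$ curvature, this volume bound and the Sobolev inequality is an orbifold point [BKN, Theorem 5.1]. The volume of the annuli shows that its group has order $k$.

**Step III.** Suppose that the assumption of Step II fails. Fix a slightly larger concentric ball. In it choose bad pairs $(y_i,s_i)$ for which the ratio of $s_i$ to the distance from the boundary is at most twice its infimum. The infimum is positive for each $i$, because $h_i$ is smooth, and it tends to zero. Rescale so that $s_i=1$. Then there are no bad pairs with $s\le\frac14$ on balls whose radii tend to infinity. Step II gives a complete orbifold limit $(Z,y)$, and $\Theta(\infty)\ge1/k$.

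We have $\sigma(y_i)\le\delta'$. If $\sigma(y_i)\to0$, then $y$ is an orbifold point of order $k$. Otherwise volume convergence gives $\Theta(y,\sigma)\le\frac1k+\delta'$ for some $\sigma\le\delta'$. In both cases $\Theta(y,\delta')\le\frac1k+\delta'$. By Lemma 2.4, $(y,1)$ is $\delta/2$-conical, necessarily of order $k$. The annulus consists of smooth points, so $(y_i,1)$ is $\delta$-conical of order $k$ for large $i$. This is a contradiction. ∎

## 3. On parabolic ends

In this section $(M,h)$ satisfies the hypotheses of Theorem 1.1. "Far" means outside a sufficiently large compact set, and "unbounded" means not relatively compact.

### 3.1. Preliminaries

Since the volume is finite, the cutoffs $\gamma_j$ satisfy $\|\nabla\gamma_j\|_{L^2}\to0$. Hence
$$\text{(1.1) holds for all bounded locally Lipschitz functions vanishing near }K.\tag{3.1}$$
This does not use the finiteness of the number of ends.

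**Lemma 3.1.** *Every far, closed, connected, two-sided hypersurface separates $M$.*

*Proof.* Let $\alpha$ be a closed and coclosed 1-form in $L^2$, and put $\phi=(|\alpha|^2+\epsilon^2)^{1/2}$. The Bochner formula and the refined Kato inequality $|\nabla\alpha|^2\ge\frac43|\nabla|\alpha||^2$ give
$$\Delta\phi\ge\frac{|\nabla\phi|^2}{3\phi}-|\mathrm{Ric}|\phi .$$
Multiply by $\eta^2$, where $\eta$ has compact support in $M\setminus K$. Integrate, apply (1.1) to $\eta\sqrt\phi$, and let $\epsilon\to0$. This gives
$$\|\eta^2\alpha\|_{L^2}\le C\|\mathrm{Ric}\|_{L^2(\operatorname{supp}\eta)}\|\eta^2\alpha\|_{L^2}+C\int|\nabla\eta|^2|\alpha| .$$
Take $\eta=\eta_0\gamma_j$, where $\eta_0$ has far support and equals 1 near infinity. The Ricci term is absorbed, and
$$\int|\nabla\gamma_j|^2|\alpha|\le\|\nabla\gamma_j\|_{L^4}^2\|\alpha\|_{L^2}\to0 .$$
So $\|\alpha\|_{L^2(M)}\le C\|\alpha\|_{L^2(K')}$ for a fixed compact set $K'$. By elliptic estimates, the space of such forms has finite dimension.

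Each class in the image of $H^1_c(M;\mathbb R)\to H^1(M;\mathbb R)$ contains such a form, obtained by projecting off the $L^2$ closure of $dC_c^\infty$. So this image has finite dimension, and finitely many loops detect it. A two-sided closed hypersurface that misses these loops has zero intersection number with every loop. If it is connected, it separates. ∎

Enlarge $K$ so that it is connected and contains these loops, and so that each component of $M\setminus K$ has exactly one end. Fix such a component $U$.

Let $\rho(x)$ be the infimum of the lengths of divergent curves starting at $x$. Balls about $x$ of radius less than $\rho(x)$ are relatively compact. If $\rho\ge r>0$ along a divergent sequence, the lower volume bound would give infinitely many disjoint balls of definite volume. Hence $\rho$ is finite and tends to 0 at infinity. It is positive and 1-Lipschitz.

From each point starts a *descending ray*, that is, a unit speed curve along which $\rho$ decreases to 0 at unit rate. In particular $|\nabla\rho|=1$ almost everywhere. The metric
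$$h_*=\rho^{-2}h$$
is complete. We mark its balls, distances and volumes with a star.

### 3.2. Blow-up limits

Let $x_i\to\infty$, and rescale $h$ and $\rho$ so that $\rho(x_i)=1$. Proposition 2.3 applies to $B(y_i,\rho(y_i)/2)$ for every divergent sequence $y_i$. So a subsequence of $(M,h_*,x_i)$ converges. The limit $X$ carries a Ricci-flat orbifold metric $h$ and a function $\rho$ with descending rays, and $\rho^{-2}h$ is complete. We call $X$ a *blow-up limit*.

We say that $X$ is *conical* on an open set if this set has no singular points and on it $(h,\rho)$ is locally isometric to $(g_0,|z|)$ on $\mathbb R^4\setminus\{0\}$.

For a compactly supported Lipschitz function $\varphi$, on $M$ or on $X$, define the scale invariant quantity
$$D(\varphi)=\int\rho^{-3}\langle\nabla\rho,\nabla\varphi\rangle\,dv .$$
It satisfies $|D(\varphi)|\le\int|\nabla\varphi|_*dv_*$.

**Lemma 3.2.** *(a) Let $\varphi_i$ be uniformly $h_*$-Lipschitz and supported in $h_*$-balls of a fixed radius about $x_i$. If $\varphi_i$ converges to $\varphi$ on $X$, then $D(\varphi_i)\to D(\varphi)$.*

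*(b) On $X$ we have $D(\varphi)=\int\varphi\,d\nu$ for a nonnegative measure $\nu$. On any open set where $\nu$ vanishes, $X$ is conical.*

*Proof.* (a) Small neighborhoods of the singular points contribute little, by volume convergence. Elsewhere the metrics converge in $C^0$. The gradients of $\rho$ converge weakly and their norms converge to 1, so they converge strongly in $L^2$. The gradients of $\varphi_i$ converge weakly.

(b) A descending ray is minimizing, so a ray from a smooth point meets no singular point. Using the distance from points near its end as upper barriers gives $\Delta\rho\le3/\rho$ on the smooth part. Since $\rho$ is Lipschitz, this holds across the singular points too. Thus
$$\nu=\rho^{-3}(3/\rho-\Delta\rho)\,dv\ge0 .$$
Where $\nu=0$, the function $\rho$ is smooth in orbifold charts. There is no singular point there, because at such a point an invariant function has zero gradient. The Bochner formula gives $|\nabla^2\rho|^2=3/\rho^2$, hence $\nabla^2\rho=(h-d\rho^2)/\rho$. So $h$ is locally a cone, and a Ricci-flat cone of dimension 4 is flat. ∎

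### 3.3. Necks

**Lemma 3.3.** *For every $L\ge2$ there is a blow-up limit $(X,x)$, based at points of $U$, which is conical on $B_*(x,L)$.*

*Proof.* Let $\{x_\alpha\}$ be a maximal 1-separated set in $(M,h_*)$. Write $\alpha\sim\beta$ if $\operatorname{dist}_*(x_\alpha,x_\beta)\le L+1$. By the compactness of blow-up sequences, the balls $B_*(x_\alpha,L+5)$ have bounded volume and bounded overlap.

Let $\{\varphi_\alpha\}$ be the partition of unity obtained by normalizing the functions $(L-\operatorname{dist}_*(x_\alpha,\cdot))_+$. The $\varphi_\alpha$ are uniformly Lipschitz, and $\varphi_\alpha\ge c(L-\operatorname{dist}_*(x_\alpha,\cdot))_+$. If the lemma is false, Lemma 3.2 gives $c>0$ with
$$D(\varphi_\alpha)\ge c\qquad\text{for all far }x_\alpha\in U .$$

By compactness again, there are $c'\in(0,1)$ and points $x'_\alpha\in B_*(x_\alpha,1)$ such that $\|\mathrm{Rm}_h\|_{L^2}\le\varepsilon_0$ on $B_*(x_\alpha',c')$. For a Lipschitz function $\gamma$, let $\bar\gamma_\alpha$ be its mean over $B_*(x'_\alpha,c'/2)$. In any blow-up limit, two such balls lie in the smooth part and are joined there by an almost shortest path. The Poincaré inequality along a chain of charts therefore gives, with a uniform constant,
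$$|\bar\gamma_\alpha-\bar\gamma_\beta|\le C\|\nabla\gamma\|_{L^4(B_*(x_\alpha,L+5))}\qquad\text{for }\alpha\sim\beta .$$

Let $\gamma\ge0$ have compact, far support in $U$. Then
$$c\sum_\alpha\bar\gamma_\alpha^4\le D\Big(\sum_\alpha\bar\gamma_\alpha^4\varphi_\alpha\Big)\le C\sum_{\alpha\sim\beta}|\bar\gamma_\alpha^4-\bar\gamma_\beta^4|\le C\Big(\sum_\alpha\bar\gamma_\alpha^4\Big)^{3/4}\|\nabla\gamma\|_{L^4}.$$
Hence $\sum\bar\gamma_\alpha^4\le C\int|\nabla\gamma|^4$. Take $\gamma=\zeta\gamma_j$, where $\zeta$ has far support in $U$ and equals 1 near the end. The right side stays bounded and the left side tends to infinity. This is a contradiction. ∎

Define the volumes of the shells
$$V_k=\operatorname{Vol}_*\big(U\cap\{e^{-k}<\rho\le e^{-k+1}\}\big).$$

**Lemma 3.4.** $\liminf_{k\to\infty}V_k<\infty$.

*Proof.* Apply Lemma 3.3 with radius $L+4$, for a large fixed $L$. The component of the level set of $\rho$ through the base point has curvature 1 in $h_*$. Since $4>\pi$, it is a closed space form $S^3/\Gamma$. Following the flow of $\nabla\rho$, we obtain far necks $(S^3/\Gamma)\times[-L,L]\subset U$ on which
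$$h=(1+o(1))\,r_i^2e^{2t}(dt^2+g_{S^3}),\qquad\rho=(1+o(1))\,r_ie^t,\qquad r_i\to0 .$$
By Lemma 3.1, $\{t=0\}$ separates $M$ into two components $M^\pm$, labelled by the sign of $t$.

Suppose that $K\subset M^-$. Apply (3.1) to the function that equals 0 on $M^-$, equals $t$ for $0\le t\le1$, and equals 1 elsewhere. This gives $r_i^2e^{2L}\le Cr_i^2$, which is false for large $L$. So $K\subset M^+$, and hence $M^-\subset U$.

The descending ray from a point with $t=-1$ stays in $M^-$, so $M^-$ is unbounded. Since $U$ has one end, $U\cap M^+$ is relatively compact. Let $M'$ be the union of $M^-$ and the part $\{t\le2\}$ of the neck. A divergent curve starting in $U\setminus M'$ must leave $U$ or cross $\{t=2\}$. Hence $U\cap\{\rho\le er_i\}\subset M'$ for large $i$.

Apply (3.1) to a function that equals 1 on $M'$ and is cut off in $\{2\le t\le3\}$. This gives $\operatorname{Vol}M'\le Cr_i^4$. So $V_k\le C$ whenever $e^{-k}\in(r_i/e,r_i]$. ∎

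**Lemma 3.5.** *Every blow-up limit based in $U$ is a cone $(\mathbb R^4\setminus\{0\})/\Gamma$, with $\rho=|z|$.*

*Proof.* **Step I.** Suppose that $k_i\to\infty$ and $V_{k_i}$ is bounded. Rescale lengths by $e^{k_i}$. Each point of $U\cap\{\rho=2\}$ is the center of a ball of definite $h_*$-volume inside $\{1<\rho\le e\}$. So this level set is covered by boundedly many unit $h_*$-balls. Every point with larger $\rho$ is joined to it by a descending ray of $h_*$-length $\log(\rho/2)$.

Along a subsequence we therefore get a finite disjoint union $X$ of blow-up limits in which the sets $U\cap\{2\le\rho\le\Lambda\}$ converge, for every $\Lambda$. The numbers $V^X_j=\operatorname{Vol}_*(X\cap\{e^j<\rho\le e^{j+1}\})$ satisfy
$$V^X_0\le\liminf_i V_{k_i},\qquad V_j^X=\lim_iV_{k_i-j}\quad(j\ge1).$$

Let $\varphi=\min\{\log\rho,\,1,\,j+1-\log\rho\}_+$. The functions $(\varphi-\epsilon)_+$ have compact support, by the finiteness of these volumes and the lower volume bound. Letting $\epsilon\to0$ in Lemma 3.2 gives $V_0^X-V_j^X=\int\varphi\,d\nu$. Thus
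$$V_j^X\le V_0^X,\quad\text{with equality only if }X\text{ is conical on }\{1<\rho<e^{j+1}\}.\tag{3.2}$$

**Step II.** We show that $V_k$ converges to $\ell=\liminf V_k$. If it does not, choose $\tau$ with $\ell<\tau<\limsup V_k$ and $\tau/2\pi^2$ irrational. Take $m_i\to\infty$ with $V_{m_i}\to\ell$, and let $k_i$ be the largest index below $m_i$ with $V_{k_i}>\tau$. Then $k_i\to\infty$.

If $m_i-k_i$ is bounded along a subsequence, Step I at the indices $m_i$ gives $\tau\le\ell$, which is false. So $V_{k_i+4}\le\tau$ for large $i$. Step I at the indices $k_i+4$ gives
$$\tau\le V^X_4\le V_0^X\le\tau .$$
By (3.2), $X$ is conical on $\{1<\rho<e^5\}$. Its compact level set $\{\rho=e^2\}$ is a finite union of space forms $S^3/\Gamma$. So $\tau=V_4^X=\sum2\pi^2/|\Gamma|$, contradicting the choice of $\tau$.

**Step III.** Since $V_k\to\ell$, equality holds in (3.2) for every sequence $k_i\to\infty$ and every $j$. Let $x_i\to\infty$ in $U$. Apply Step I at scales $e^{-k_i}$ comparable to $\epsilon\rho(x_i)$, with $\epsilon$ arbitrarily small. It follows that the blow-up limit at $x_i$ is conical everywhere. As $\rho^{-2}h$ is complete on it, it is a cone over a space form. ∎

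### 3.4. Main result on parabolic ends

We can now prove Theorem 1.1, which we restate.

**Theorem 3.1.** *A connected, noncompact, parabolic 4-manifold with finite volume, finitely many ends, $\mathrm{Ric}\in L^2$ and (1.1) has a finite point compactification, and $\mathrm{Rm}\in L^2$.*

*Proof.* Choose points $y_k$ on one descending ray in $U$ with $\rho(y_k)=e^{-k}$. By Lemma 3.5, for large $k$ there are groups $\Gamma_k$ of order at most $k_0$ and embeddings $\Psi_k$ of $\{|\log|z|+k|\le5\}/\Gamma_k$, with $y_k$ in the image, such that
$$\Psi_k^*h=(1+o(1))g_0,\qquad\rho\circ\Psi_k=(1+o(1))|z| .$$
The map $\Psi_{k+1}^{-1}\Psi_k$ is defined on $\{|\log|z|+k|\le3\}/\Gamma_k$. After rescaling, these maps converge along subsequences to isometries that preserve $|z|$. Such isometries extend to the cones.

There are finitely many conjugacy classes of subgroups of $O(4)$ of order at most $k_0$. Composing the $\Psi_k$ successively with isometries, we may therefore assume that $\Gamma_k=\Gamma$ for large $k$ and that the transition maps tend to the identity. By Lemma 2.2 we can modify $\Psi_{k+1}$ so that it agrees with $\Psi_k$ near $\{|z|=e^{-k-1/2}\}$.

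The maps now fit together into a proper local diffeomorphism
$$\Psi:\{0<|z|\le r_0\}/\Gamma\to U,\qquad\Psi^*h\to g_0\quad\text{as }z\to0 .$$
Points with the same image have almost the same $|z|$, and on each annulus $\Psi_k^{-1}\Psi$ is an almost isometry close to the identity. So $\Psi$ is injective if $r_0$ is small. Its image is closed, unbounded and has compact boundary, so it is a neighborhood of the end of $U$. Adding the point $z=0$ to each end gives $\bar M$.

The blow-up limits are smooth and flat, so the $L^2$ norm of the curvature on $\{s/4\le|z|\le4s\}$ tends to zero with $s$. Thus each end is $\delta_0$-conical relative to $|z|$ at all small scales. Lemma 2.3 gives $\mathrm{Rm}\in L^2$. ∎

## 4. On $Q$-curvature equations

In this section $(M,g)$ is complete and satisfies (1.3). We enlarge $K$ to a smooth compact domain such that every component of $E=M\setminus K$ is unbounded.

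### 4.1. A scalar-flat background metric

On closed 4-manifolds, a conformal metric of constant scalar curvature turns a lower bound for $\int Q$ into an $L^2$ bound for the Ricci tensor (see for instance [Gu]). We adapt this idea to the ends of $M$.

**Lemma 4.1.** *There is a smooth proper function $u\ge0$ on $\bar E$ such that $h=e^{-2u}g$ is scalar-flat, has finite volume and satisfies (1.1). In the metric $h$, the functions $a=|\nabla u|^2$ and $f=-\Delta u$ satisfy*
$$f\ge a,\qquad\int_Ee^{u/2}(1+f)\,dv_h<\infty .\tag{4.1}$$

*Proof.* Take an exhaustion of $M$ by smooth domains $\Omega_j$. Solve $\Delta_gw_j=\frac16R_gw_j$ on $\Omega_j\setminus K$, with $w_j=1$ on $\partial K$ and $w_j=0$ on $\partial\Omega_j$. The $w_j$ increase to a solution $w$ with $0<w\le1$. Testing with $w_j^{1/2}$ gives
$$\int\big(\tfrac12w_j^{-1/2}|\nabla w_j|^2+\tfrac16R_gw_j^{3/2}\big)dv_g=\int_{\partial K}|\partial_\nu w_j|\le C .$$
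Apply $Y(E)>0$ to $w_j^{3/4}$, cut off near $\partial K$. In the limit,
$$\int_E\Big(w^{3/2}\big(|\nabla\log w|^2+R_g\big)+w^3\Big)dv_g<\infty .\tag{4.2}$$

For $p\ge2$ we have $\Delta w^{p/2}\ge\frac16R_gw^{p/2}$. So
$$Y(E)\|\eta w^{p/2}\|_{L^4}^2\le\int|\nabla\eta|^2w^p$$
for $\eta$ with compact support in $E$. Moser iteration gives $w(x)\le C\|w\|_{L^4(B_g(x,1))}$ for far $x$, and the right side tends to zero at infinity. Thus $u=-\log w$ is proper.

The metric $h=w^2g$ is scalar-flat and has volume $\int w^4dv_g<\infty$. It satisfies (1.1) by the conformal invariance of $Y(E)$. The scalar curvature equation reads $f=a+\frac16R_ge^{2u}$. This gives $f\ge a$ and turns (4.2) into the integral bound in (4.1). ∎

We extend $u$ smoothly to $M$. From now on all quantities refer to $h$ unless marked otherwise. Put $q=Q_ge^{4u}$, so that $q^-\in L^1$. Since $h$ is scalar-flat on $E$, equation (1.2) becomes
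$$q+\tfrac12|\mathrm{Ric}|^2=-\operatorname{div}J,\qquad J=\nabla f-2\mathrm{Ric}(\nabla u).\tag{4.3}$$

### 4.2. Preliminary estimates

**Lemma 4.2.** *We have $q\in L^1$, $\mathrm{Ric}\in L^2$, and*
$$\sup_{T\ge0}\int_{E\cap\{T\le u\le T+1\}}f^2\,dv<\infty .\tag{4.4}$$

*Proof.* Let $\epsilon=1/200$, $T\ge0$ and $\Lambda\ge1$. Define
$$\chi=\big(1+e^{(u-T)/2}\big)^{-3},\qquad\vartheta=(1+f/\Lambda)^{-\epsilon},\qquad G=\int_0^f(1+t/\Lambda)^{-\epsilon}dt .$$
We regard $\chi$ as a function of $u$ and $\vartheta$ as a function of $f$. Put $\psi=-\chi'$ and $s=e^{(u-T)/2}/(1+e^{(u-T)/2})\in(0,1)$. Then
$$\psi=\tfrac32s\chi,\qquad\psi'=(\tfrac12-2s)\psi,\qquad f\vartheta\le G\le f,\qquad|\vartheta'|a\le\epsilon\vartheta,\qquad\frac{\vartheta^2}{|\vartheta'|}\le\frac{\Lambda+f}\epsilon .$$

By the completeness of $g$, for each $r\ge1$ there is a compactly supported cutoff $\eta$ that equals 1 within $g$-distance $r$ of $K$ and has $|\nabla\eta|_g\le1/r$. Thus $|\nabla\eta|\le e^u/r$.

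Test (4.3) on $E$ with $\eta^2\chi\vartheta$. All boundary terms on $\partial K$ below are bounded independently of $T$, $\Lambda$ and $r$, and we write them as $C_0$. We estimate $\int\langle J,\nabla(\eta^2\chi\vartheta)\rangle$ in two parts.

*The derivative falls on $\chi$.* Since $\vartheta\nabla f=\nabla G$, an integration by parts turns this part into
$$\int\Big(\eta^2G(\psi'a-\psi f)+2\eta\psi G\langle\nabla\eta,\nabla u\rangle+2\eta^2\psi\vartheta\,\mathrm{Ric}(\nabla u,\nabla u)\Big)+C_0 .$$
The Ricci tensor is trace free, so
$$2\psi\,\mathrm{Ric}(\nabla u,\nabla u)\le\sqrt3\,\psi|\mathrm{Ric}|a\le\tfrac{15}{32}\chi|\mathrm{Ric}|^2+\tfrac{12}5s\psi a^2 .$$
Put $y=a/f\in[0,1]$, with $y=0$ where $f=0$. Then $\vartheta a^2\le Gfy^2$. Moreover
$$1-(\tfrac12-2s)y-\tfrac{12}5sy^2\ge\tfrac1{10},$$
because the left side is concave in $y$ and equals $1$ at $y=0$ and $\frac12-\frac25s$ at $y=1$. Finally,
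$$2\eta\psi G\langle\nabla\eta,\nabla u\rangle\le\epsilon\eta^2\psi Gf+\epsilon^{-1}\psi f|\nabla\eta|^2 .$$
So this part is at most
$$\int\Big(\tfrac{15}{32}\eta^2\chi\vartheta|\mathrm{Ric}|^2-(\tfrac1{10}-\epsilon)\eta^2\psi Gf+C\chi f|\nabla\eta|^2\Big)+C_0 .$$

*The derivative falls on $\vartheta$ or $\eta$.* Since $\vartheta'<0$, Young's inequality gives
$$\langle J,\eta^2\chi\vartheta'\nabla f\rangle\le-\tfrac12\eta^2\chi|\vartheta'||\nabla f|^2+2\epsilon\,\eta^2\chi\vartheta|\mathrm{Ric}|^2,$$
$$\langle J,2\eta\chi\vartheta\nabla\eta\rangle\le\tfrac12\eta^2\chi|\vartheta'||\nabla f|^2+\epsilon\,\eta^2\chi\vartheta|\mathrm{Ric}|^2+C\chi(\Lambda+f)|\nabla\eta|^2 .$$
The terms in $|\nabla f|^2$ cancel.

Since $\frac12-\frac{15}{32}-3\epsilon>\frac1{100}$, adding the two parts yields
$$\int_E\eta^2\Big(\chi\vartheta q^++\tfrac1{100}\chi\vartheta|\mathrm{Ric}|^2+\tfrac1{100}\psi Gf\Big)\le\int_Eq^-+C_0+C\int_E\chi(\Lambda+f)|\nabla\eta|^2 .$$
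We have $\chi|\nabla\eta|^2\le e^{3T/2}r^{-2}e^{u/2}$. By (4.1), the last integral tends to zero as $r\to\infty$. Next let $\Lambda\to\infty$. We obtain
$$\int_E\big(\chi q^++\chi|\mathrm{Ric}|^2+\psi f^2\big)\le C,$$
with $C$ independent of $T$. Since $\psi\ge c>0$ on $\{T\le u\le T+1\}$, this gives (4.4). Letting $T\to\infty$ gives the other two assertions. ∎

**Corollary 4.1.** *$M$ is parabolic.*

*Proof.* Let $\gamma_j=\min\{1,(2-u/j)_+\}$. Since $|\nabla u|^4\le f^2$, (4.4) gives $\int|\nabla\gamma_j|^4\le Cj^{-3}$. ∎

In particular (3.1) holds. In [MQ] each singular point carries an atom of definite size of the measure $\Delta^2u$. The next lemma is the intrinsic counterpart of that fact.

**Lemma 4.3.** *$M$ has finitely many ends.*

*Proof.* Let $U$ be an unbounded component of the complement of a smooth compact domain containing $K$.

**Step I.** We show that the limit
$$m(U)=\lim_{T\to\infty}\frac1T\int_{U\cap\{u<T\}}f^2$$
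exists. Let $\zeta$ be smooth, zero near $K$, and equal to the indicator function of $U$ outside a compact set. Let $\chi$ be a smooth function that decreases from 1 to 0 on $[0,1]$, and put $\psi=-\chi'$. Test (4.3) with $\zeta\chi(u-T)$. By Lemma 4.2,
$$\int_U\Big(\psi(u-T)f^2-\psi'(u-T)af-2\psi(u-T)\mathrm{Ric}(\nabla u,\nabla u)\Big)$$
converges as $T\to\infty$, to $\int\langle J,\nabla\zeta\rangle-\int\zeta(q+\frac12|\mathrm{Ric}|^2)$. The Ricci term tends to zero by (4.4) and $\mathrm{Ric}\in L^2$.

Now average over $T\in[0,S]$. The integrals in $T$ of $\psi(u-T)$ and $\psi'(u-T)$ equal 1 and 0, except where $u$ is within distance 1 of $0$ or $S$. By (4.4) the exceptional sets contribute $O(1/S)$. So $m(U)$ exists. Also by (4.4), the sum of $m(U)$ over any disjoint family of such sets $U$ is bounded by a fixed constant.

**Step II.** We show that $C_S^2\,m(U)\ge e^{-9}$. Put
$$\mu(t)=\operatorname{Vol}(U\cap\{u>t\}),\qquad N(t)=\int_{U\cap\{t<u<t+1\}}f^2 .$$
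For large $t$, apply (3.1) to the function $\min\{(u-t)_+,1\}$ on $U$. Since $a\le f$, the Cauchy–Schwarz inequality gives
$$\mu(t+1)\le C_S^2N(t)\mu(t).$$
Suppose that $C_S^2m(U)<e^{-9}$. The inequality between arithmetic and geometric means then gives $\mu(t)\le Ce^{-9t}$. Hence $\int_Ue^{8u}dv<\infty$.

Let $\delta_K=\operatorname{dist}_g(\cdot,K)$ and $\lambda(r)=\operatorname{Vol}(U\cap\{\delta_K>r\})$. For large $r$, apply (3.1) to $\min\{(\delta_K-r)_+/s,1\}$ on $U$. Its gradient is at most $e^u/s$, so
$$\lambda(r+s)^{1/2}\le\frac{C_S}{s^2}\int_{U\cap\{\delta_K>r\}}e^{2u}\le\frac C{s^2}\lambda(r)^{3/4}.$$
Thus $\lambda(r+s)\le Cs^{-4}\lambda(r)^{3/2}$, and De Giorgi's iteration gives $\lambda(r)=0$ for some finite $r$. This is impossible, because $g$ is complete and $U$ is unbounded.

Steps I and II bound the number of unbounded components of the complement of any compact set. ∎

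### 4.3. Main result on the conformal type

We restate Theorem 1.2 and prove it.

**Theorem 4.1.** *A complete, connected, noncompact 4-manifold satisfying (1.3) is conformal to a metric $h$ that has a finite point compactification and $\mathrm{Rm}_h\in L^2$. Moreover $Q_g\in L^1$ and $W_g\in L^2$. Conversely, the existence of such a metric $h$ implies $Y(M\setminus K)>0$ for some compact set $K$.*

*Proof.* By Lemmas 4.1–4.3 and Corollary 4.1, the metric $h=e^{-2u}g$ satisfies all the hypotheses of Theorem 3.1. So it has a finite point compactification and $\mathrm{Rm}_h\in L^2$. We have $|Q_g|dv_g=|q|dv_h$ and $|W_g|^2dv_g=|W_h|^2dv_h$, and both are integrable.

Conversely, a continuous metric satisfies (1.1) on small punctured neighborhoods of the points $p_j$, with a constant that stays bounded as they shrink. The $L^2$ norm of $R_h$ on these neighborhoods tends to zero. By Hölder's inequality their union has positive Yamabe constant. ∎

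**Remark 4.1.** None of the three conditions in (1.3) can be dropped.

1. Hyperbolic space has $Q=6$ and $Y>0$. It is not parabolic, so no conformal metric on it has a finite point compactification.

2. The product $\mathbb H^2\times S^2$ has $R=0$ and $Y>0$. It is conformal to $S^4\setminus S^1$, which is not parabolic. The manifolds of [Me] have $R>0$, $Y>0$ and infinite topological type. By Theorem 4.1 they must have $\int Q^-dv=\infty$.

3. Let $N$ be an infinite cyclic cover of $(S^1\times S^2)\#(S^1\times S^2)$, with a periodic metric $g_N$ of positive scalar curvature. Let $t$ be a smooth function that increases by 1 under the generating deck transformation, and put $\phi=\exp(-\epsilon\sqrt{1+t^2})$. The metric $g_N+\phi^2d\theta^2$ on $N\times S^1$ is complete. Its scalar curvature $R_N-2\Delta\phi/\phi$ is positive for small $\epsilon$. Its volume is finite and its curvature is bounded together with all derivatives, so $Q\in L^1$ and $W\in L^2$. Its first Betti number is infinite.

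**Remark 4.2.** In [MQ, Theorem 1.5], the metric $g$ is conformal to a smooth metric near a compact set $S$ and is complete near $S$. After changing $g$ away from $S$ and doubling a compact neighborhood, we may assume that $M$ is the complement of $S$ in a closed manifold. By [MQ, Theorem 1.3], $S$ has Hausdorff dimension at most 1. So it has neighborhoods of arbitrarily small volume, and these have positive Yamabe constant. The ends of $M$ correspond to the components of $S$, so there are finitely many components. Each is a point, since $M$ is parabolic and a nondegenerate continuum has positive 4-capacity. Hence $S$ is finite.
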